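# Morse inequalities for Bott–Chern classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the transcendental strong Morse inequalities in every degree, for all real closed $(1,1)$-forms, under a hypothesis on $H^2(X,\mathcal O_X)$ that involves no Kähler metric. The hypothesis holds for all $n$-folds of algebraic dimension at least $n-2$, all threefolds with a meromorphic fibration, all twistor spaces, and the Kähler manifolds for which Liu–Ma–Marinescu–Qin treated degree one. In degree one we obtain closed positive currents whose mass is at least the Morse integral. Combined with a theorem of Boucksom–Guedj–Lu, this proves Demailly's conjecture for those of these manifolds that have the bounded mass property.

## Introduction

Let $X$ be a connected compact complex manifold of dimension $n\ge2$. Boucksom, Guedj and Lu [BGL, Theorem C] proved that $X$ lies in the Fujiki class $\mathcal C$ if and only if it has the bounded mass property and carries a closed Bott–Chern class of positive volume. To apply this criterion one needs a closed positive current. A conjecture of Demailly predicts that such a current can be produced from a smooth form of arbitrary sign.

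For a real $(1,1)$-form $\theta$, let $X(\theta,q)$ be the set where $\theta$ is nondegenerate with exactly $q$ negative eigenvalues. Put
$$
M_q(\theta):=(-1)^q\int_{X(\theta,q)}\theta^n,\qquad M_{\le q}(\theta):=\sum_{j=0}^q(-1)^{q-j}M_j(\theta),\qquad M_{\le-1}:=0 .
$$
If $\theta$ represents $c_1(L)$ for a holomorphic line bundle $L$, the holomorphic Morse inequalities [Dem85] state that
$$
\sum_{j\le q}(-1)^{q-j}h^j(X,kL)\le \frac{k^n}{n!}M_{\le q}(\theta)+o(k^n).
$$
The conjecture [BDPP13, Conjecture 10.1(i)] is the transcendental form of the case $q=1$. It says that if $\theta$ is closed and $M_0(\theta)>M_1(\theta)$, then $\{\theta\}$ is big and $\mathrm{vol}(\{\theta\})\ge M_0(\theta)-M_1(\theta)$.

The weak version, for differences of nef classes on Kähler manifolds, is due to Popovici [Pop16], Witt Nyström [WN19] and Tosatti [Tos26]. Liu, Ma, Marinescu and Qin [LMMQ26] recently proved the strong version for projective manifolds, for Kähler threefolds, and for all of $\mathcal C$ under a nonvanishing hypothesis. These results concern degree one, and they assume that $X$ is already in $\mathcal C$. We remove the first restriction and replace the second by the following condition.

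Call *tower* a composition $\pi\colon Y\to X$ of projective bundles and modifications between manifolds. We say that $X$ has the *stable support property* if there are a tower $\pi\colon Y\to X$ and a proper analytic subset $Z\subset Y$ such that $\pi^*\sigma|_{Y\setminus Z}=0$ for all $\sigma\in H^2(X,\mathcal O_X)$. For $Y=X$ and $Z$ a divisor, this is the support property of [LMMQ26].

**Theorem A.** *Assume $X$ has the stable support property. Any two smooth representatives $\theta,\theta'$ of a class in $H^{1,1}_{\rm BC}(X,\mathbb R)$ satisfy*
$$
M_{\le q}(\theta)+M_{\le q-1}(\theta')\ge0,\qquad 0\le q\le n. \tag{M}
$$

For a line bundle, (M) is what remains of the strong Morse inequalities after eliminating the numbers $h^j(X,kL)$. Conversely, (M) supplies substitutes for these numbers. Following Demailly [Dem10], consider $M_{\le q}(\alpha):=\inf_{\theta\in\alpha}M_{\le q}(\theta)$, and set
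$$
\hat h^q(\alpha):=M_{\le q}(\alpha)+M_{\le q-1}(\alpha).
$$

**Theorem B.** *Assume $X$ has the stable support property, and pick $\alpha\in H^{1,1}_{\rm BC}(X,\mathbb R)$. The numbers $\hat h^q(\alpha)$ are finite and nonnegative. For every smooth $\theta\in\alpha$,*
$$
\sum_{j\le q}(-1)^{q-j}\hat h^j(\alpha)\le M_{\le q}(\theta),\qquad \hat h^q(\alpha)\le M_q(\theta).
$$
*Moreover $\sum_q(-1)^q\hat h^q(\alpha)=\alpha^n$ and $\hat h^q(-\alpha)=\hat h^{n-q}(\alpha)$.*

Our next result provides manifolds to which this applies.

**Theorem C.** *The stable support property holds in each of the following cases:*

1. *$X$ has algebraic dimension at least $n-2$;*
2. *$n=3$ and $X$ has a dominant meromorphic map to a compact curve or surface;*
3. *$X$ is the twistor space of a compact anti-self-dual $4$-manifold;*
4. *$H^2(X,\mathcal O_X)$ is spanned by cup products from $H^1(X,E)\otimes H^1(X,E^*)$, for some holomorphic vector bundle $E$.*

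By [LMMQ26] it also holds for manifolds in $\mathcal C$ of nonnegative Kodaira dimension, and for all of $\mathcal C$ under their nonvanishing hypothesis (see §3.4).

Finally we return to degree one. Write $T_{\rm ac}$ for the absolutely continuous part of a positive current $T$.

**Theorem D.** *Assume $X$ has the stable support property. Let $\theta$ be a closed real $(1,1)$-form with $V:=M_0(\theta)-M_1(\theta)>0$.*

1. *For each volume form $\mu>0$ of mass one, $\{\theta\}$ contains a closed positive current $T$ with $T_{\rm ac}^n\ge V\mu$ almost everywhere.*
2. *If $X$ has the bounded mass property, then $\{\theta\}$ is big, $\mathrm{vol}(\{\theta\})\ge V$, and $X\in\mathcal C$.*

*In particular Demailly's conjecture holds for every twistor space.*

These results fall short of the full conjecture in two respects. We do not know whether every compact complex manifold has the stable support property. We also obtain bigness only under the bounded mass property, which can fail [XZ26].

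Our proof uses the almost holomorphic line bundles of Laeng [Lae02] and Demailly [Dem10]. From [LMMQ26] we take three ideas: concentrating their $(0,2)$-curvature near a divisor, changing the metric by a nonnegative potential that vanishes there, and passing to projective bundles.

In degree one it suffices to count almost holomorphic sections. In higher degree, the almost $\bar\partial$-closed forms make up an infinite dimensional space, and one cannot divide by exact forms because $\bar\partial^2\neq0$. We therefore replace dimensions by the spectral flow of $\bar\partial^*\bar\partial$ along the change of metric. This flow is asymptotic to a difference of Morse integrals (Lemma 2.3), and it has a lower bound that does not depend on the new metric (Lemma 2.4).

## 1. Morse integrals

We write $dd^c=\frac i{2\pi}\partial\bar\partial$ and fix a Gauduchon metric $\omega$ on $X$, so that $dd^c\omega^{n-1}=0$ [Gau77]. We say that $X$ *satisfies* (M) if the conclusion of Theorem A holds on $X$.

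### 1.1. Towers

For $q=1$ the next lemma is contained in [LMMQ26, Lemmas 3.4 and 3.5].

**Lemma 1.1.** *Let $\pi\colon Y\to X$ be a tower. Then $H^2(Y,\mathcal O_Y)=\pi^*H^2(X,\mathcal O_X)$. If $Y$ satisfies* (M), *so does $X$.*

*Proof.* We may assume $\pi$ is a single modification or projective bundle. In both cases $\pi_*\mathcal O_Y=\mathcal O_X$ and the higher direct images vanish, which gives the first point. Pulling back by a modification does not change Morse integrals.

Let $\pi$ be a $\mathbb P^d$-bundle, and let $\eta$ be a curvature form of $\mathcal O(1)$ that is positive on the fibers. Split $T_Y$ into its vertical part and the $\eta$-orthogonal complement, and write $\eta=\eta_v+\eta_h$ accordingly. For $\varepsilon>0$, the index of $\pi^*\theta+\varepsilon\eta$ is that of $\pi^*\theta+\varepsilon\eta_h$ on the horizontal part, and
$$
(\pi^*\theta+\varepsilon\eta)^{n+d}=\tbinom{n+d}d\varepsilon^d\,\eta_v^d\wedge(\pi^*\theta+\varepsilon\eta_h)^n .
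$$
The function equal to $|\det A|$ on Hermitian matrices of index $q$, and to $0$ elsewhere, is continuous. Therefore
$$
M_q(\pi^*\theta+\varepsilon\eta)=\tbinom{n+d}d\varepsilon^d\big(M_q(\theta)+o(1)\big).
$$
Apply (M) to $\pi^*\theta+\varepsilon\eta$ and $\pi^*\theta'+\varepsilon\eta$, and let $\varepsilon\to0$. ∎

### 1.2. Cutting off near a divisor

The following is a Hermitian version of [LMMQ26, Lemma 2.4].

**Lemma 1.2.** *Let $Z\subset X$ be a divisor, $\theta$ a real $(1,1)$-form and $\psi\ge0$ a smooth function. There are smooth functions $\psi_\delta\ge0$, each vanishing near $Z$, such that for all $q$*
$$
\lim_{\delta\to0}M_q(\theta+dd^c\psi_\delta)=M_q(\theta+dd^c\psi).
$$

*Proof.* Let $\rho=\log|s|^2\le-1$, where $s$ is a section defining $Z$. Then $dd^c\rho$ is bounded on $X\setminus Z$. Pick a smooth $\chi\colon\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Set $\psi_\delta:=\chi(\delta\rho)\psi$.

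We have $\psi_\delta=\psi$ outside $\{\delta\rho\le-1\}$, a set whose volume tends to $0$. With $S_\delta:=\{-2\le\delta\rho\le-1\}$, the Cauchy–Schwarz inequality gives
$$
\pm(\theta+dd^c\psi_\delta)\le C\big(\omega+\delta^2\mathbf 1_{S_\delta}\,d\rho\wedge d^c\rho\big).
$$
Hence
$$
|(\theta+dd^c\psi_\delta)^n|\le C^n\big(\omega^n+n\delta^2\mathbf 1_{S_\delta}\,d\rho\wedge d^c\rho\wedge\omega^{n-1}\big).
$$
It remains to bound the integral of the last term. Take a smooth convex function $g$, constant on $(-\infty,-3]$, with $g''\ge1$ on $[-2,-1]$. The Gauduchon condition yields
$$
0=\int_X dd^c g(\delta\rho)\wedge\omega^{n-1}=\int_X\big(\delta^2g''(\delta\rho)\,d\rho\wedge d^c\rho+\delta g'(\delta\rho)\,dd^c\rho\big)\wedge\omega^{n-1}.
$$
Thus $\delta^2\int_{S_\delta}d\rho\wedge d^c\rho\wedge\omega^{n-1}=O(\delta)$. ∎

## 2. Spectral flow and the Morse inequalities

The main result of this section holds on every compact complex manifold.

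**Theorem 2.1.** *Let $U\subset X$ be an open set such that each class in $H^{0,2}(X)$ has a smooth representative supported in $U$. Let $\theta$ be a closed real $(1,1)$-form, and let $\psi\ge0$ be a smooth function that vanishes on $U$. Then*
$$
M_{\le p+1}(\theta)+M_{\le p}(\theta+dd^c\psi)\ge0,\qquad 0\le p\le n-1 .
$$

We keep this notation until the end of §2.3.

### 2.1. Almost holomorphic line bundles

Choose closed real $2$-forms $\gamma_1,\dots,\gamma_b$ whose classes form a basis of the integral lattice in $H^2(X,\mathbb R)$. Each $\gamma_i^{0,2}$ is $\bar\partial$-closed, so there is a $(0,1)$-form $a_i$ with $\gamma_i^{0,2}-\bar\partial a_i$ supported in $U$. Replacing $\gamma_i$ with $\gamma_i-d(a_i+\bar a_i)$, we may assume that $\gamma_i^{0,2}$ is supported in $U$.

Write $[\theta]=\sum x_i[\gamma_i]$. By Dirichlet's theorem there are integers $m_{i,k}$ with $m_{i,k}-kx_i\to0$ along a sequence of integers $k\to\infty$. The closed form
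$$
k\theta+\sum_i(m_{i,k}-kx_i)\gamma_i
$$
is integral. It is thus the Chern form of a smooth Hermitian line bundle $L_k$ with a unitary connection $\nabla$.

For $t\in[0,1]$ put
$$
w_t:=e^{-kt\psi/2},\qquad D_t:=w_t\,\nabla^{0,1}\,w_t^{-1}=\nabla^{0,1}+\tfrac{kt}2\,\bar\partial\psi\wedge\cdot\ .
$$
This is the $(0,1)$-part of the unitary connection $\nabla+\frac{kt}2(\bar\partial\psi-\partial\psi)$, whose Chern form is $k(\theta+t\,dd^c\psi)+o(1)$ in $C^\infty$. We have
$$
D_t^2=\sigma_k\wedge\cdot\,,
$$
where the $(0,2)$-form $\sigma_k$ is independent of $t$, is supported in $U$, and tends to $0$ uniformly. For $k$ large, every $L_k$-valued $(0,p)$-form $s$ therefore satisfies
$$
\|\sigma_k\wedge s\|\le\|s\|_{L^2(U)}. \tag{2.1}
$$

Let $\mathcal H^p$ be the space of $L^2$ forms of type $(0,p)$ with values in $L_k$, and let $D_t^p\colon\mathcal H^p\to\mathcal H^{p+1}$ be the closure of $D_t$. By Friedrichs' lemma, the minimal and maximal extensions of a first order operator on $X$ coincide. The elliptic operator $\Box_p(t):=D_tD_t^*+D_t^*D_t$ on $\mathcal H^p$ has discrete spectrum. Let $\nu_p(t,\Lambda)$ be the number of its eigenvalues in $[0,\Lambda]$.

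We use Demailly's Weyl law for such sequences of connections. See [Dem85] and [Dem10, Theorem 1.12], and also [LMMQ26, Theorem 2.13].

**Theorem 2.2** (Demailly). *For each $t$ and $p$,*
$$
\lim_{\lambda\to0^+}\ \limsup_{k\to\infty}\ \Big|\frac{n!}{k^n}\,\nu_p(t,\lambda k)-M_p(\theta+t\,dd^c\psi)\Big|=0 .
$$

No Kähler condition is involved here. The count is local, and on a ball the connection is unitarily equivalent, up to a $1$-form tending to $0$, to the Chern connection of the $k$-th power of a fixed Hermitian holomorphic line bundle.

### 2.2. Spectral flow

Fix $\Lambda\ge4$. Let $P(t)$, $t\in[0,1]$, be a path of nonnegative self-adjoint operators that is continuous in the norm resolvent sense. Assume each $P(t)$ has discrete spectrum in $(1,\infty)$, and let $N(t;I)$ count its eigenvalues in an interval $I$.

Choose $0=t_0<\dots<t_r=1$ and levels $\Lambda_i>\Lambda$ such that $\Lambda_i$ lies outside the spectrum of $P(t)$ for all $t\in[t_{i-1},t_i]$. The net number of eigenvalues that enter $[0,\Lambda]$ is
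$$
\mathrm{sf}(P):=\sum_i\Big(N\big(t_{i-1};(\Lambda,\Lambda_i]\big)-N\big(t_i;(\Lambda,\Lambda_i]\big)\Big).
$$
This integer is independent of the choices. It is additive under direct sums and concatenation, and invariant under homotopies with fixed endpoints [BLP05]. For the Laplacians,
$$
\mathrm{sf}(\Box_p)=\nu_p(1,\Lambda)-\nu_p(0,\Lambda). \tag{2.2}
$$

We shall meet paths $T_t^*T_t$ and $T_tT_t^*$, where $T_t=T_0+tB$ with $T_0$ closed and $B$ bounded. These are norm resolvent continuous. Indeed they are the two blocks of the square of the self-adjoint operator $\left(\begin{smallmatrix}0&T_t^*\\T_t&0\end{smallmatrix}\right)$, which depends on $t$ through a bounded perturbation.

### 2.3. Two estimates

Fix $k$ so large that (2.1) holds, and set
$$
A_p(t):=(D_t^p)^*D_t^p,\qquad A_{-1}:=0 .
$$
Let $e_p$ be the total number of eigenvalues of $\Box_p(0)$ and $\Box_p(1)$ in $[\Lambda-1,\Lambda+1]$.

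**Lemma 2.3.** *Each $A_p(t)$ has discrete spectrum in $(1,\infty)$, and*
$$
\big|\mathrm{sf}(A_p)+\mathrm{sf}(A_{p-1})-\mathrm{sf}(\Box_p)\big|\le e_p .
$$

*Proof.* Consider $T_t:=(D_t,D_t^*)\colon\mathcal H^p\to\mathcal H^{p+1}\oplus\mathcal H^{p-1}$. We have $T_t^*T_t=\Box_p(t)$. Hence $T_tT_t^*$ has the same nonzero spectrum as $\Box_p(t)$, with the same multiplicities.

For smooth $(f,g)\in\mathcal H^{p+1}\oplus\mathcal H^{p-1}$,
$$
\|T_t^*(f,g)\|^2=\|D_t^*f\|^2+\|D_tg\|^2+2\,\mathrm{Re}\langle f,\sigma_k\wedge g\rangle .
$$
Smooth forms are a core for the quadratic forms on both sides. Thus
$$
T_tT_t^*=\big(D_t^p(D_t^p)^*\oplus A_{p-1}(t)\big)+K,
$$
where $K$ is self-adjoint, independent of $t$, and of norm at most $1$ by (2.1).

Put $P(t,r):=T_tT_t^*-rK$ for $r\in[0,1]$. This is a convex combination of two nonnegative operators. The essential spectrum of $P(t,0)$ is contained in $\{0\}$, so that of $P(t,r)$ is contained in $[0,1]$. Since $D_t^p(D_t^p)^*$ and $A_p(t)$ have the same nonzero spectrum, the first assertion follows. We also get
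$$
\mathrm{sf}\,P(\cdot,0)=\mathrm{sf}(\Box_p),\qquad \mathrm{sf}\,P(\cdot,1)=\mathrm{sf}(A_p)+\mathrm{sf}(A_{p-1}).
$$

By homotopy invariance, these two integers differ by at most $|\mathrm{sf}\,P(0,\cdot)|+|\mathrm{sf}\,P(1,\cdot)|$. For fixed $t$, the eigenvalues of $P(t,r)$ in $(1,\infty)$ move with speed at most $\|K\|\le1$ as $r$ varies. Only those that start in $[\Lambda-1,\Lambda+1]$ can cross $\Lambda$, which gives the bound $e_p$. ∎

**Lemma 2.4.** *We have $\mathrm{sf}(A_p)\ge-\nu_{p+1}(0,2\Lambda)$.*

*Proof.* Let $E\subset\mathcal H^p$ be the spectral subspace of $A_p(0)$ for $[0,\Lambda]$. Let $G\subset\mathcal H^{p+1}$ be the spectral subspace of $\Box_{p+1}(0)$ for $[0,2\Lambda]$. The operator $D_0$ is bounded on $E$, so
$$
W:=\{s\in E\mid D_0s\perp G\}
$$
is closed in $E$, of codimension at most $\dim G=\nu_{p+1}(0,2\Lambda)$.

*Step 1: $W$ keeps low energy for all $t$.* Take $s\in W$ and put $f:=D_0s$. Since $s\in E$,
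$$
\|D_0^*f\|^2=\|A_p(0)s\|^2\le\Lambda\langle A_p(0)s,s\rangle=\Lambda\|f\|^2 .
$$
Also $D_0f=\sigma_k\wedge s$. So $f$ lies in the form domain of $\Box_{p+1}(0)$, and $f\perp G$ gives
$$
2\Lambda\|f\|^2\le\|D_0f\|^2+\|D_0^*f\|^2\le\|s\|^2_{L^2(U)}+\Lambda\|f\|^2 .
$$
Now $w_t\le1$ on $X$, and $w_t=1$ on $U$. Hence
$$
\|D_t(w_ts)\|^2=\|w_tf\|^2\le\|f\|^2\le\Lambda^{-1}\|s\|_{L^2(U)}^2\le\Lambda^{-1}\|w_ts\|^2 . \tag{2.3}
$$

*Step 2: the flow is a difference of codimensions.* For $\Lambda'\ge\Lambda$, let $\Pi(t,\Lambda')$ be the spectral projection of $A_p(t)$ for $[0,\Lambda']$. By (2.3),
$$
\|(1-\Pi(t,\Lambda'))w_ts\|\le\Lambda^{-1}\|w_ts\|\qquad(s\in W).
$$
The map
$$
J(t,\Lambda'):=\Pi(t,\Lambda')\,w_t\colon W\to\mathrm{ran}\,\Pi(t,\Lambda')
$$
is therefore injective with closed range. Let $c(t,\Lambda')\in\mathbb N\cup\{\infty\}$ be the codimension of this range. Since $J(t,\Lambda)=\Pi(t,\Lambda)J(t,\Lambda')$, additivity of the index gives
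$$
c(t,\Lambda')=c(t,\Lambda)+N\big(t;(\Lambda,\Lambda']\big).
$$

Choose $t_i,\Lambda_i$ as in §2.2. On $[t_{i-1},t_i]$ the projection $\Pi(t,\Lambda_i)$ is norm continuous. The index of semi-Fredholm operators is locally constant, so $c(t,\Lambda_i)$ is constant on this interval.

As $c(0,\Lambda)=\dim E/W$ is finite, all these codimensions are finite. Summing over $i$, we obtain
$$
\mathrm{sf}(A_p)=c(1,\Lambda)-c(0,\Lambda)\ge-\dim E/W\ge-\nu_{p+1}(0,2\Lambda).\qquad∎
$$

*Proof of Theorem 2.1.* Take the alternating sum of Lemma 2.3 over the degrees $0,\dots,p$, and use (2.2) and Lemma 2.4. This gives
$$
\sum_{j\le p}(-1)^{p-j}\big(\nu_j(1,\Lambda)-\nu_j(0,\Lambda)\big)+\nu_{p+1}(0,2\Lambda)\ge-\sum_{j\le p}e_j .
$$
Moreover $e_j\le\sum_{t=0,1}\big(\nu_j(t,2\Lambda)-\nu_j(t,\Lambda/2)\big)$.

Set $\Lambda=\lambda k$, multiply by $n!/k^n$, and let first $k\to\infty$, then $\lambda\to0$. By Theorem 2.2 the right-hand side disappears, and
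$$
M_{\le p}(\theta+dd^c\psi)-M_{\le p}(\theta)+M_{p+1}(\theta)\ge0 .
$$
This is the claim, since $M_{\le p+1}=M_{p+1}-M_{\le p}$. ∎

### 2.4. Proof of Theorem A

After a further modification, the set $Z$ in the stable support property becomes a divisor. By Lemma 1.1 we may thus assume that each class in $H^{0,2}(X)$ vanishes outside a divisor $Z\subset X$.

Let $\sigma$ be a $\bar\partial$-closed $(0,2)$-form, and write $\sigma=\bar\partial a$ on $X\setminus Z$. Given a neighborhood $U$ of $Z$, pick a smooth function $\chi$ that vanishes near $Z$, with $1-\chi$ compactly supported in $U$. Then $\sigma-\bar\partial(\chi a)$ is supported in $U$. So Theorem 2.1 applies to every neighborhood of $Z$.

Write $\theta'=\theta+dd^c\psi$. Adding a constant, we may assume $\psi\ge0$. For $q\ge1$, apply Theorem 2.1 with $p=q-1$ to the functions $\psi_\delta$ of Lemma 1.2, and let $\delta\to0$. For $q=0$ there is nothing to prove. ∎

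## 3. The stable support property

If a modification of $X$ has the stable support property, so does $X$. We use this freely below.

### 3.1. Cup products

**Lemma 3.1.** *Let $\mathcal R$ be a coherent sheaf on $X$, locally free on a nonempty Zariski open set $X^\circ$. Let $a_1,\dots,a_N\in H^1(X,\mathcal R)$. Assume each $\sigma\in H^2(X,\mathcal O_X)$ satisfies*
$$
\sigma|_{X^\circ}=\sum_i\langle a_i,b_i\rangle\quad\text{for some }b_i\in H^1(X^\circ,\mathcal R^*).
$$
*Then $X$ has the stable support property.*

*Proof.* Replacing $\mathcal R$ with $\mathcal R^{\oplus N}$, we may take $N=1$. By [Ros68] and resolution of singularities, there is a modification $\nu\colon X'\to X$, isomorphic over $X^\circ$, such that $F:=\nu^*\mathcal R/\text{torsion}$ is locally free. The image $a$ of $a_1$ in $H^1(X',F)$ defines an extension
$$
0\to F\to E\to\mathcal O_{X'}\to0 .
$$
Let $Y=\mathbb P(E)$ be the bundle of lines in $E$. Outside $\mathbb P(F)$, the tautological line maps isomorphically onto $\mathcal O$, so it splits the extension. The pullback of $a$ therefore vanishes there. We may take for $Z$ the union of $\mathbb P(F)$ and the preimage of $X\setminus X^\circ$. ∎

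This proves Theorem C(4). It applies for instance when cup product with a class in $H^1(X,\Omega^1_X)$ maps $H^1(X,T_X)$ onto $H^2(X,\mathcal O_X)$, even if the deformations of $X$ are obstructed.

### 3.2. Fibrations

**Lemma 3.2.** *Let $S$ be a compact surface with Kodaira dimension $0$ and $p_g(S)=1$. The pairing $H^1(S,\Omega_S^1)\otimes H^1(S,T_S)\to H^2(S,\mathcal O_S)$ is onto.*

*Proof.* Let $\nu\colon S\to S_0$ be the map to the minimal model. Then $S_0$ is a K3 surface, a torus or a primary Kodaira surface. It has a nowhere vanishing holomorphic $2$-form $\tau$, and $h^1(S_0,\Omega^1)$ equals $20$, $4$ or $2$ respectively [BHPV04].

Pick $0\ne a\in H^1(S_0,\Omega^1)$. Then $a\otimes\tau$ is nonzero in $H^1(S_0,\Omega^1\otimes K)$. It stays nonzero on the complement of any finite set, because a vector bundle on a surface has no local cohomology in degree one at a point. Hence $\nu^*a\otimes\nu^*\tau\ne0$ in $H^1(S,\Omega^1_S\otimes K_S)$.

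Serre duality gives $b\in H^1(S,T_S)$ with $\int_S\langle\nu^*a,b\rangle\wedge\nu^*\tau\ne0$. Since $h^2(S,\mathcal O_S)=1$, the pairing is onto. ∎

*Proof of Theorem C(1).* After a modification, the algebraic reduction is a holomorphic map $f\colon X\to B$ with connected fibers onto a projective manifold of dimension at least $n-2$. Let $B^\circ$ be an affine Zariski open set over which $f$ is smooth, and set $X^\circ:=f^{-1}(B^\circ)$. Since $B^\circ$ is Stein, every coherent sheaf $\mathcal F$ satisfies
$$
H^i(X^\circ,\mathcal F)=H^0(B^\circ,R^if_*\mathcal F). \tag{3.1}
$$
If $R^2f_*\mathcal O_X$ is torsion, we shrink $B^\circ$ and get $H^2(X^\circ,\mathcal O)=0$, which finishes the proof.

Otherwise the general fiber is a surface with $p_g\ge1$. Each sheaf $f_*K_X^m$ has rank at most one. If not, for $A$ sufficiently ample, the ratio of two suitable sections of $K_X^m\otimes f^*A$ would be a meromorphic function that is not constant on the fibers. So a very general fiber satisfies the assumptions of Lemma 3.2.

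Put $\mathcal R:=\Omega^1_{X/B}$. By generic base change and Lemma 3.2, the morphism of coherent sheaves
$$
R^1f_*\mathcal R\otimes R^1f_*\mathcal R^*\to R^2f_*\mathcal O_X
$$
is generically onto. We shrink $B^\circ$ so that it is onto over $B^\circ$.

Choose $A$ so ample that $R^1f_*\mathcal R\otimes A$ is globally generated and $H^2(B,f_*\mathcal R\otimes A)=0$. Generating sections then lift to classes $a_1,\dots,a_N\in H^1(X,\mathcal R\otimes f^*A)$. Pairing with them gives a surjection
$$
R^1f_*(\mathcal R^*\otimes f^*A^{-1})^{\oplus N}\to R^2f_*\mathcal O_X
$$
over $B^\circ$. By Cartan's Theorem B it is onto on sections. In view of (3.1), Lemma 3.1 applies to $\mathcal R\otimes f^*A$. ∎

*Proof of Theorem C(2).* The case of a curve follows from (1). In the other case, we resolve the indeterminacies and apply the flattening theorem [Hir75]. This gives a possibly singular modification $X_1\to X$ and a map $f\colon X_1\to S$ onto a smooth compact surface. All fibers of $f$ have dimension one, and $f$ is smooth over a nonempty Zariski open set $S^\circ$.

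Put $\mathcal R:=R^1f_*\mathcal O_{X_1}$. Since $R^2f_*\mathcal O_{X_1}=0$, the Leray spectral sequence attaches to each $\sigma\in H^2(X,\mathcal O_X)$ a class $a_\sigma\in H^1(S,\mathcal R)$.

Shrink $S^\circ$ so that it is noncompact and $\mathcal R$ is locally free on it, and put $X^\circ:=f^{-1}(S^\circ)$. A coherent sheaf on a connected noncompact surface has no $H^2$ [Siu69]. This has two consequences:

- the map $H^2(X^\circ,\mathcal O)\to H^1(S^\circ,\mathcal R)$ is injective;
- the identity of $\mathcal R$, viewed as a section of $R^1f_*f^*\mathcal R^*$ over $S^\circ$, lifts to a class $b\in H^1(X^\circ,f^*\mathcal R^*)$.

By multiplicativity of the Leray spectral sequence, $\langle f^*a_\sigma,b\rangle$ maps to $\pm a_\sigma$ in $H^1(S^\circ,\mathcal R)$. Hence $\sigma|_{X^\circ}=\pm\langle f^*a_\sigma,b\rangle$. Letting $\sigma$ run through a basis, we conclude by Lemma 3.1 on a resolution of $X_1$. ∎

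### 3.3. Twistor spaces

*Proof of Theorem C(3).* The Penrose transform sends $\tau\in H^1(X,K_X)$ to the field on the $4$-manifold whose value at a point is the restriction of $\tau$ to the corresponding twistor line. This transform is injective [Hit80]. As $H^1(X,K_X)$ is finite dimensional, there are lines $\ell_1,\dots,\ell_N$ such that
$$
H^1(X,K_X)\to\bigoplus_iH^1(\ell_i,K_X|_{\ell_i})
$$
is injective.

By Serre duality, each class in $H^2(X,\mathcal O_X)$ is then represented by a $\bar\partial$-closed current of the form
$$
\tau\mapsto\sum_i\int_{\ell_i}\langle\tau,g_i\rangle,\qquad g_i\in H^0(\ell_i,K_{\ell_i}\otimes K_X^{-1}).
$$
Such a class vanishes outside $\bigcup_i\ell_i$. ∎

### 3.4. Manifolds in the Fujiki class

Let $X$ be Kähler, and let $B$ be a smooth Kähler model of the base of its maximal rationally connected quotient, of dimension $d$. If $d\le1$, then $X$ is projective and Theorem C(1) applies. Otherwise assume one of the following:

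- $c_1(K_B)$ is the class of an effective $\mathbb R$-divisor;
- $H^0(B,\Omega_B^{d-1})\ne0$.

Then [LMMQ26, §0.2, Proposition 3.1, Lemma 4.1] provide a projective bundle over a modification of $X$ on which every class in $H^2(\mathcal O)$ vanishes outside a divisor. So $X$ has the stable support property.

The first condition holds when $X$ has nonnegative Kodaira dimension. Hypothesis (NV) of [LMMQ26] asserts that it always holds. Under that hypothesis, Theorems A and B apply to all of $\mathcal C$.

## 4. Asymptotic cohomology and volumes

### 4.1. The functions $\hat h^q$

*Proof of Theorem B.* By (M), $M_{\le q}(\alpha)\ge-M_{\le q-1}(\theta')$ for any $\theta'\in\alpha$, so $M_{\le q}(\alpha)$ is finite. Taking both infima in (M) gives $\hat h^q(\alpha)\ge0$.

By construction
$$
\sum_{j\le q}(-1)^{q-j}\hat h^j(\alpha)=M_{\le q}(\alpha)\le M_{\le q}(\theta).
$$
Adding two consecutive inequalities yields $\hat h^q(\alpha)\le M_q(\theta)$. For $q=n$ we have $M_{\le n}(\theta)=(-1)^n\alpha^n$ for every $\theta\in\alpha$, which gives the formula for $\alpha^n$.

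Finally $M_j(-\theta)=M_{n-j}(\theta)$, so
$$
M_{\le q}(-\theta)=(-1)^{n-q}\alpha^n+M_{\le n-q-1}(\theta),\qquad -1\le q\le n .
$$
Take infima and add the identities for $q$ and $q-1$. This gives $\hat h^q(-\alpha)=\hat h^{n-q}(\alpha)$. ∎

**Corollary 4.1.** *Assume $X$ has the stable support property, and pick $\alpha\in H^{1,1}_{\rm BC}(X,\mathbb R)$.*

1. *Suppose one representative of $\alpha$ has at most $q$ negative eigenvalues at each point, and another has at least $q$ at each point. Then $(-1)^q\alpha^n\ge0$.*
2. *Suppose $\alpha=\{\beta-\gamma\}$, where $\beta,\gamma\ge0$ are smooth and possibly not closed. Then $\hat h^q(\alpha)\le\binom nq\int_X\beta^{n-q}\wedge\gamma^q$.*
3. *Suppose $X$ is Kähler and $\alpha$ is nef. Then $\sum_{j\ge q}(-1)^{j-q}M_j(\theta)\ge0$ for every smooth $\theta\in\alpha$ and every $q\ge1$.*

*Proof.* In (1), the bound $\hat h^j\le M_j$ shows that $\hat h^j(\alpha)=0$ for $j\ne q$. Hence $(-1)^q\alpha^n=\hat h^q(\alpha)\ge0$.

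In (2) we may assume $\beta>0$, after adding $\varepsilon\omega$ to both forms. Let $\lambda_1\ge\dots\ge\lambda_n\ge0$ be the eigenvalues of $\gamma$ with respect to $\beta$. On $X(\beta-\gamma,q)$,
$$
|(\beta-\gamma)^n|\le\lambda_1\cdots\lambda_q\,\beta^n\le\tbinom nq\beta^{n-q}\wedge\gamma^q .
$$

In (3), apply (2) with $\gamma$ a small multiple of a Kähler form. This gives $\hat h^j(\alpha)=0$ for $j\ge1$. Therefore
$$
\sum_{j\ge q}(-1)^{j-q}M_j(\theta)=(-1)^q\alpha^n+M_{\le q-1}(\theta)\ge\sum_{j\ge q}(-1)^{j-q}\hat h^j(\alpha)=0.\qquad∎
$$

**Remark 4.2.** For $X\in\mathcal C$ one has $\hat h^0=\mathrm{vol}$, by [LMMQ26, Corollary 0.5]. For $q>0$ we do not claim that $\hat h^q(c_1(L))$ equals the growth rate of $h^q(X,kL)$. That would require a converse to the Morse inequalities.

### 4.2. From Morse integrals to currents

The next statement holds on any compact complex manifold. Its proof combines Lamari's Hahn–Banach argument [Lam99, Lemma 3.3] with a linear equation for Gauduchon metrics. For Kähler manifolds, compare [LMMQ26, Proposition 5.3].

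**Proposition 4.3.** *Let $\theta$ be closed, and assume $M_0(\theta+dd^c\psi)\ge V>0$ for all smooth $\psi$. For each volume form $\mu>0$ of mass one, $\{\theta\}$ contains a positive current $T$ with $T_{\rm ac}^n\ge V\mu$.*

*Proof.* Let $\mathcal P$ be the cone of smooth strictly positive $(n-1,n-1)$-forms. Each $\Omega\in\mathcal P$ equals $g^{n-1}$ for a unique Hermitian form $g$. Set
$$
\Phi(\Omega):=V^{1/n}\int_X(g^n/\mu)^{1-1/n}\mu .
$$
Locally the integrand is a fixed positive multiple of $(\det\Omega)^{1/n}$. So $\Phi$ is concave and homogeneous of degree one.

Suppose $dd^c\Omega=0$, and put $c:=\int\theta\wedge\Omega\big/\int g^n$. The linear equation $(\theta+dd^c\psi)\wedge g^{n-1}=c\,g^n$ has a smooth solution [Gau77]. The form $\theta+dd^c\psi$ is positive somewhere, so $c>0$. Where it is positive, the arithmetic–geometric inequality gives $(\theta+dd^c\psi)^n\le c^ng^n$. Hence $V\le c^n\int g^n$, and Jensen's inequality yields
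$$
\int_X\theta\wedge\Omega\ge V^{1/n}\Big(\int_Xg^n\Big)^{1-1/n}\ge\Phi(\Omega).
$$

The convex cone $\{(\Omega,t)\mid\Omega\in\mathcal P,\ t<\Phi(\Omega)\}$ is open for the uniform norm. We have just shown that it misses the subspace $\{(\Omega,\int\theta\wedge\Omega)\mid dd^c\Omega=0\}$. By Hahn–Banach, some continuous functional $(\Omega,t)\mapsto T(\Omega)-\kappa t$ is positive on the cone and vanishes on the subspace.

Clearly $\kappa\ge0$. Testing on $\omega^{n-1}$ excludes $\kappa=0$, so we normalize $\kappa=1$. Then $T\ge\Phi$ on $\mathcal P$, and $T$ is a positive current. Since $T-\theta$ annihilates all $dd^c$-closed forms, $T$ lies in $\{\theta\}$, as in [Lam99].

By continuity $T\ge\Phi$ also holds on forms $\chi g^{n-1}$, where $g>0$ has constant coefficients in a chart and $\chi\ge0$ is a test function. Thus, almost everywhere and for all $g$ in a countable dense set,
$$
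T_{\rm ac}\wedge g^{n-1}\ge V^{1/n}(g^n/\mu)^{1-1/n}\mu .
$$
Minimizing over $g$ with fixed determinant gives $T_{\rm ac}^n\ge V\mu$. ∎

### 4.3. A criterion for the Fujiki class

Recall that $X$ has the *bounded mass property* if the masses $\int_X(\omega+dd^c\varphi)^n$ are bounded as $\varphi$ ranges over smooth $\omega$-psh functions. Under this assumption, [BGL, §§2–3] prove the following for a class $\alpha\in H^{1,1}_{\rm BC}(X,\mathbb R)$:

- the non-pluripolar mass of any positive current in $\alpha$ is at most $\mathrm{vol}(\alpha)$;
- if $\mathrm{vol}(\alpha)>0$, then $\alpha$ is big and $X\in\mathcal C$.

*Proof of Theorem D.* Theorem A with $q=1$ gives $M_0(\theta+dd^c\psi)\ge V$ for all smooth $\psi$. Proposition 4.3 then proves (1).

For (2), it suffices to check that the non-pluripolar product $T^n$ dominates $T_{\rm ac}^n$. When $T$ has bounded local potentials, this follows from regularization by convolution and Fatou's lemma. The general case reduces to this one by truncation and plurifine locality [BT87]. Hence $\mathrm{vol}(\{\theta\})\ge\int_XT^n\ge V>0$, and the result of [BGL] applies.

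Twistor spaces have the stable support property by Theorem C(3), and the bounded mass property by [AGL23]. ∎

We end with a version of the weak Morse inequality in which neither form is assumed closed.

**Corollary 4.4.** *Assume $X$ has the stable support property. Let $\beta,\gamma$ be Hermitian forms with $d\beta=d\gamma$ and*
$$
V:=\int_X\beta^n-n\int_X\beta^{n-1}\wedge\gamma>0 .
$$
*Then $\{\beta-\gamma\}$ contains a closed positive current $T$ with $\int_XT_{\rm ac}^n\ge V$. If $X$ also has the bounded mass property, this class is big and its volume is at least $V$.*

*Proof.* Let $\lambda_i>0$ be the eigenvalues of $\gamma$ with respect to $\beta$. If at most one of them is $\ge1$, then $\prod(1-\lambda_i)\ge1-\sum\lambda_i$. Otherwise $1-\sum\lambda_i<0$. Integrating against $\beta^n$ gives $M_0(\beta-\gamma)-M_1(\beta-\gamma)\ge V$, and Theorem D applies. ∎
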